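\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\p{\partial}\def\ve{\varepsilon}\def\ls{\lesssim}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fm{\mathfrak m}
\def\bD{\mathbf D}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cC{\mathcal C}
\def\cT{\mathcal T}\def\cE{\mathcal E}\def\sE{\mathsf E}\def\sB{\mathsf B}
\def\la{\langle}\def\ra{\rangle}\def\Rm{\mathrm{Rm}}\def\Ric{\mathrm{Ric}}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Curl}{Curl}\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}

\title{Global stability of Minkowski space-time for the\\
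Einstein--Yang--Mills--Higgs equations with massive charged fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the future nonlinear stability of Minkowski space-time for the Einstein--Yang--Mills--Higgs equations in $3+1$ dimensions, for every compact gauge group and every nondegenerate Higgs vacuum. The data are small, smooth, and equal to Kerr--Newman data outside a ball. No symmetry is assumed, and the total charge may be nonzero. This covers the Einstein--Maxwell--Klein--Gordon system with a massive charged field, and the bosonic sector of the Standard Model coupled to gravity. The same proof gives the future stability of the Milne space-times for these equations.
\end{abstract}

\section{Introduction}

This paper concerns small solutions of the Einstein equations with matter that is both massive and charged. Such matter appears in models of charged gravitational collapse, and in gauge theories whose symmetry is only partly broken.

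Let $G$ be a compact Lie group with an invariant inner product on its Lie algebra $\fg$. Let $V$ be a finite-dimensional orthogonal representation of $G$, and let $U:V\to\R$ be smooth and invariant. For a Lorentzian metric $g$, a connection $\bD=\nabla+A$ with curvature $F$, and a $V$-valued field $\Phi$, consider
\begin{equation}\label{EYMH}
\left\{\begin{aligned}
&\Ric_{\mu\nu}-\tfrac12Rg_{\mu\nu}=T_{\mu\nu},\qquad
\bD^\mu F_{\mu\nu}=J(\Phi,\bD_\nu\Phi),\qquad \bD^\mu\bD_\mu\Phi=U'(\Phi),\\
&T_{\mu\nu}=\la F_{\mu\lambda},F_\nu{}^\lambda\ra+\la\bD_\mu\Phi,\bD_\nu\Phi\ra
-g_{\mu\nu}\big(\tfrac14\la F_{\lambda\sigma},F^{\lambda\sigma}\ra+\tfrac12\la\bD_\lambda\Phi,\bD^\lambda\Phi\ra+U(\Phi)\big),
\end{aligned}\right.
\end{equation}
where $\la J(\Phi,\Pi),X\ra=\la X\Phi,\Pi\ra$ for $X\in\fg$. We fix a nondegenerate vacuum, that is, a point $\Phi_0\in V$ with
\begin{equation}\label{vac}
U(\Phi_0)=0,\qquad U'(\Phi_0)=0,\qquad U''(\Phi_0)>0\ \text{ on }\ V_\perp:=(\fg\Phi_0)^\perp.
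\end{equation}
Let $G_0$ be the stabilizer of $\Phi_0$, let $\fh$ be its Lie algebra, and put $\fm=\fh^\perp$. There are two basic examples.
\begin{itemize}
\item The massive Einstein--Maxwell--Klein--Gordon system: $G=U(1)$, $V=\mathbb C$, $U=\frac12|\Phi|^2$, $\Phi_0=0$.
\item The bosons of the Standard Model: $G=SU(3)\times SU(2)\times U(1)$, $V=\mathbb C^2$, and $U=c(|\Phi|^2-|\Phi_0|^2)^2$ with $c>0$, $\Phi_0\ne0$. Here $\fh=\mathfrak{su}(3)\oplus\mathfrak u(1)$.
\end{itemize}

For $m\in\R$, $Q\in\fh$ and $|\alpha|\le\frac12$, system \eqref{EYMH} has on $\{|x|>\frac12\}$ the Kerr--Newman solution
\begin{equation}\label{KN}
\begin{gathered}
g=\eta+\frac{r^2(2mr-\frac12|Q|^2)}{r^4+\alpha^2x_3^2}\,\ell\otimes\ell,\qquad
A=\frac{r^3}{r^4+\alpha^2x_3^2}\,\ell\,Q,\qquad \Phi=\Phi_0,\\
\ell=-dt+\frac{(rx_1+\alpha x_2)dx_1+(rx_2-\alpha x_1)dx_2}{r^2+\alpha^2}+\frac{x_3dx_3}{r},\qquad
\frac{x_1^2+x_2^2}{r^2+\alpha^2}+\frac{x_3^2}{r^2}=1,
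\end{gathered}
\end{equation}
where $\eta$ is the Minkowski metric and $r>0$.

An initial data set $\mathcal I=(\bar g,K,\bar A,E,\Phi,\Pi_0)$ consists of the induced metric, the shape operator, the induced connection, the electric field, the Higgs field and its normal covariant derivative. It is always assumed to solve the constraint equations. We consider smooth data on $\R^3$ which, for $|x|\ge1$, agree with those induced by \eqref{KN} on a smooth graph $\{t=2+\chi(x)\}$. The Boyer--Lindquist slices are such graphs. With $N=250$ and $\mathcal I_0=(dx^2,0,0,0,\Phi_0,0)$, put
\begin{equation}\label{eps}
\ve:=|m|+|Q|+|\chi(0)|+\|\nabla\chi\|_{C^{N+7}(\R^3)}+\|\mathcal I-\mathcal I_0\|_{H^{N+6}(|x|<2)}.
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{vac}. There are $\ve_0,C>0$ such that, if $\ve\le\ve_0$, the data have a smooth globally hyperbolic future development which solves \eqref{EYMH} and is future causally geodesically complete. It is the union of two regions.

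On $\Omega=\{2+\chi(x)\le t\le\sqrt{9+|x|^2}\}$ the solution is $C\ve$-close in $C^2$ to $(\eta,0,\Phi_0)$, and equals \eqref{KN} for $|x|\ge5$. The future of $\Omega$ is $[3,\infty)\times\Sigma$ with $\Sigma=\R^3$. There $g=-ds^2+s^2\gamma$, where $\gamma$ is an $s$-dependent metric on $\Sigma$, and
\begin{equation}\label{decay}
\begin{gathered}
\operatorname{dist}(\Phi,G\Phi_0)+|\bD\Phi|+|F^\fm|\le C\ve s^{-3/2},\qquad |F^\fh|\le C\ve s^{-1.999},\\
|\mathrm{Riem}(g)|\le C\ve s^{-2.9},\qquad |\gamma-\gamma_\infty|_\gamma\le C\ve s^{-0.9}.
\end{gathered}
\end{equation}
Here $\gamma_\infty$ is a complete hyperbolic metric, so that $-ds^2+s^2\gamma_\infty$ is flat. Space-time tensors are measured with $ds^2+s^2\gamma$, and $F$ is split in a gauge where $\Phi-\Phi_0$ is small and lies in $V_\perp$. Moreover, after parallel transport along the $s$-lines, the massive fields scatter in the sense of \eqref{scat}.
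\end{theorem}

Theorem \ref{thm1} follows from a result for hyperboloidal data, which needs no assumption on supports and includes closed spatial sections.

\begin{theorem}\label{thm2}
Assume \eqref{vac}, and let $(\Sigma,h)$ be a complete oriented hyperbolic $3$-manifold with positive injectivity radius. Consider data on $\Sigma$ with $\bar g=9\gamma$ and $K=\frac13(1+\kappa)$, such that
\begin{equation}\label{eps2}
\|(\gamma-h,\bar A,\Phi-\Phi_0)\|_{H^{N+1}(\Sigma,h)}+\|(\kappa,E,\Pi_0)\|_{H^N(\Sigma,h)}\le\ve
\end{equation}
and all higher Sobolev norms of these quantities are finite. If $\ve$ is small, then \eqref{EYMH} has a smooth solution on $[3,\infty)\times\Sigma$ with $g=-ds^2+s^2\gamma$ and these data at $s=3$. It is future causally geodesically complete and satisfies \eqref{decay} and \eqref{scat}.
\end{theorem}

\begin{remark}
The condition at spatial infinity is of the kind used in \cite{LR05,LM,QW}. In vacuum such data are produced by gluing \cite{CoS}. The radius of the ball is immaterial, since rescaling $g$ only changes $U$ and the inner product on $\fg$.

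For the first example, charged data without symmetry can be written down. Take $K=0$, $\bar A=0$, a real $\Phi$ and an imaginary $\Pi_0$, both radial, small and supported in $\{|x|<\frac34\}$. The constraints are then ordinary differential equations, and the exterior is Reissner--Nordstr\"om up to gauge. Now multiply $\Pi_0$ by an arbitrary smooth phase inside an open set where $\Phi=0$. This leaves the constraints unchanged.
\end{remark}

\begin{remark}
We do not treat general asymptotically flat tails, or fermions. The decay in \eqref{decay} is measured in the proper time and the rest frames of a family of freely falling observers. The value of $N$ and the decimal exponents are not optimal.
\end{remark}

Let us place these theorems among earlier results. The stability of Minkowski space-time in vacuum is due to Christodoulou and Klainerman \cite{CK}; see \cite{LR05,LR10} for the proof in wave coordinates. For massless matter we mention the Einstein--Maxwell system \cite{BZ}, the massless charged scalar field treated by Kauffman and Lindblad \cite{KL}, and the exterior results for Yang--Mills fields in \cite{MY,Gh}. A massive neutral scalar field was treated by LeFloch and Ma \cite{LM} and by Q.~Wang \cite{QW} for data that are Schwarzschild outside a compact set, and by Ionescu and Pausader \cite{IP} without this restriction. See \cite{LMZ} for massive Dirac fields. Without gravity, the massive Maxwell--Klein--Gordon equations were solved in \cite{KWY,FWY}, and the completely broken $U(1)$ model in \cite{DLW}. To our knowledge, stability with both gravity and a massive field charged under a massless gauge field was not known, even for $G=U(1)$.

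The closed Milne space-times are stable in vacuum \cite{AM}, with Maxwell fields or charged collisionless matter \cite{BFK,BF}, and with a neutral Klein--Gordon field \cite{JW,FW}. The work closest to Theorem \ref{thm2} is that of J.~Wang and Yuan \cite{WY} on the open Milne space-time with a neutral scalar field. We take the use of Gaussian coordinates from \cite{WY,QW}.

We turn to the ideas of the proof. Its plan shares some features with the work of Hou, Tao and Yin \cite{HTY} on wave systems on $\R^2\times\mathbb T$. They split the solution into a massless and a massive part, and commute only with vector fields that both parts admit, which excludes scaling. The top-order energy is allowed to grow, and the decay of each part is recovered by a separate argument that loses derivatives. The null forms are absorbed through the extra control of good derivatives given by Alinhac's ghost weight \cite{Al}.

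Here the splitting is given by the Higgs vacuum, and covariant derivatives along the slices $\{s=\mathrm{const}\}$ replace the boosts and rotations. We rescale each field by its linear decay rate and use the time $\tau=\log s$. The effect of gravity on the matter then decays exponentially in $\tau$. The massive fields reduce to ordinary differential equations along the $s$-lines, as in \cite{Kl}. The effect of the rescaled massless gauge field $\psi$, however, does not decay.

We first show that the spatial current generated by the massive fields is integrable in $\tau$, so that $\psi$ stays small in $L^2$. If $\fh$ is not abelian, this is not yet enough, because Sobolev's inequality only gives
\[
\tfrac{d}{d\tau}\|\psi\|_{H^1}\ls\|\psi\|_{L^2}^{1/2}\|\psi\|_{H^1}^{3/2}+\cdots .
\]
Lemma \ref{lem:null} replaces this by a linear bound, with a rate proportional to the small $L^2$ norm. In that lemma the fluxes through all light cones play the role of the ghost weight. Its proof combines the covariant Kirchhoff formula of \cite{EM,ChS,KR07}, the control of null forms by fluxes from \cite{KM,KR05}, and an integration by parts on the cone as in \cite{GS}. It uses no choice of gauge and no dispersion, which is why closed $\Sigma$ are allowed.

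Section 2 contains the reduced equations, the basic lemmas and the bootstrap assumptions. Section 3 gives the low-order and pointwise estimates, and Section 4 the top-order energy estimate. The theorems are proved in Section 5.

\medskip\noindent\textbf{Notations:}
\begin{itemize}
\item $\tau=\log s$, $\tau_0=\log3$ and $\delta=1/(4N)=10^{-3}$.
\item $D$ is the Levi-Civita connection of $\gamma$ coupled to the connection $a$ of Section 2.1. The operators $\curl$, $\dv$ and $\Delta=D^kD_k$ are formed with $D$.
\item $\|\cdot\|$ is the $L^2(\Sigma,\gamma)$ norm, $\|\phi\|_k^2=\sum_{l\le k}\|D^l\phi\|^2$, and $\|\phi\|_{C^k}=\sum_{l\le k}\|D^l\phi\|_{L^\infty}$.
\item On complex bundles, $\la\cdot,\cdot\ra$ is the real part of the Hermitian product. Lie brackets are extended complex bilinearly, and $[\phi\times\phi']_k=\epsilon_{klm}[\phi_l,\phi'_m]$.
\item $L(\cdot)$ and $*$ denote linear and bilinear expressions with constant coefficients in orthonormal frames. By $q(\cdot,\cdot)$ we denote a bilinear expression whose coefficients are smooth in the small field $\varphi$ of Section 2.1 and polynomial in $s^{-1/2}$. All are $SO(3)\times G_0$-equivariant, so the product and chain rules hold for $D$.
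\item $\Rm$ is the curvature of $\gamma$, and $\widehat\Rm$ is its difference from the tensor of constant curvature $-1$.
\item Constants in $\ls$ depend only on $G,V,U,\Phi_0$, the inner products and $(\Sigma,h)$.
\end{itemize}

\section{Preliminaries and bootstrap assumptions}

\subsection{The massive and massless modes}

Let $g=-ds^2+s^2\gamma$, and write the shape operator of the slices as $K=s^{-1}(1+\kappa)$. Then $\p_\tau\gamma=2\kappa$. Let $e_0=\p_s$, and let $e_k=s^{-1}X_k$, $k=1,2,3$, complete it to an oriented orthonormal frame that is parallel along $e_0$. The components of a space-time tensor in this frame are regarded as tensors on $(\Sigma,\gamma)$, written in the $\gamma$-orthonormal frame $X_k$. In particular,
\[
E_k=F(e_0,e_k),\quad B_k=\tfrac12\epsilon_{klm}F(e_l,e_m),\quad \Pi_0=\bD_{e_0}\Phi,\quad \Pi_k=\bD_{e_k}\Phi,\quad \Pi=(\Pi_1,\Pi_2,\Pi_3).
\]

Suppose that $\Phi$ lies in a small tubular neighbourhood of $G\Phi_0$. Projection to the nearest point of the orbit reduces the structure group to $G_0$. In any local gauge of the reduced bundle,
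\[
\Phi=\Phi_0+\varphi,\quad\varphi\in V_\perp,\qquad A=a+W,\quad a\in\fh,\quad W\in\fm.
\]
Here $a$ is a $G_0$-connection and $W$ is a tensor, with components $W_\mu=W(e_\mu)$. On components we set $D_\tau=\p_\tau+a(\p_\tau)$. All norms below are independent of the remaining gauge freedom.

Put $V_\parallel=\fg\Phi_0$. By \eqref{vac}, the maps
\[
\Theta:\fm\to V_\parallel,\quad\Theta X=X\Phi_0,\qquad\qquad \Xi=\big(U''(\Phi_0)|_{V_\perp}\big)^{1/2}
\]
are $G_0$-equivariant isomorphisms. Since the orbit consists of critical points of $U$, we have $U'(\Phi)=\Xi^2\varphi+q(\varphi,\varphi)$. Also $J(\Phi_0,\Pi_\mu)=\Theta^*\Pi_\mu^\parallel\in\fm$. The $a$-covariant derivatives of $\varphi$ lie in $V_\perp$, so
\begin{equation}\label{W}
\Pi_\mu^\parallel=\Theta W_\mu+(W_\mu\varphi)^\parallel .
\end{equation}
Thus $W_\mu$ is a linear function of $\Pi_\mu^\parallel$, with coefficients smooth in $\varphi$.

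The massive modes are $v=(w,z)$, where
\[
w=(w_1,\dots,w_4)=s^{3/2}(E^\fm,\Pi^\parallel,\Xi\varphi,\Pi_0^\perp),\qquad
z=(z_1,z_2,z_3)=s^{3/2}(B^\fm,\Pi_0^\parallel,\Pi^\perp).
\]
Let $\mathbb E,\mathbb H$ be the electric and magnetic parts of the Weyl tensor, and let $\pi$ be the trace-free part of $T_{kl}$. The massless modes are
\[
\cF=s^2(E^\fh+iB^\fh),\qquad \theta=s^{1/2}\kappa,\qquad \cC=s^3(\mathbb E+\tfrac12\pi-i\mathbb H).
\]
We write $u=(v,\cF,\theta)$ and $\cT=s^3T$. Finally, let $f$ be the curvature of $a$, and put
\[
\psi=\sE+i\sB,\qquad \sE_k=f(\p_\tau,X_k),\qquad \sB_k=\tfrac12\epsilon_{klm}f(X_l,X_m).
\]

\begin{lemma}\label{lem:matter}
Up to terms of the form $s^{-1/2}q(v,u)$,
\begin{equation}\label{eq:v}
\begin{aligned}
D_\tau w_1&=-s\Theta^*w_2-\tfrac12w_1-\curl z_1,&\qquad D_\tau z_1&=-\tfrac12z_1+\curl w_1,\\
D_\tau w_2&=s\Theta w_1+\tfrac12w_2+Dz_2,& D_\tau z_2&=-\tfrac32z_2+\dv w_2,\\
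D_\tau w_3&=s\Xi w_4+\tfrac32w_3,& D_\tau z_3&=\tfrac12z_3+Dw_4,\\
D_\tau w_4&=-s\Xi w_3-\tfrac32w_4+\dv z_3,
\end{aligned}
\end{equation}
and, up to terms of the same form,
\begin{equation}\label{eq:z}
s\Theta z_1=\curl w_2,\qquad s\Theta^*z_2=-\dv w_1,\qquad s\Xi z_3=Dw_3.
\end{equation}
Moreover,
\begin{align}
D_\tau\cF&=i\curl\cF+q(z,v)+iq(v,v)+s^{-1/2}\theta*\cF,\qquad \dv\cF=q(v,v),\label{eq:F}\\
\psi&=\cF+s^{-1}\big(q(z,v)+iq(v,v)\big),\label{eq:psi}
\end{align}
where in $q(z,v)+iq(v,v)$ both forms are real.
\end{lemma}

\begin{proof}
Let $\cD_\tau=D_\tau+sW_0$ and $\cD_k=D_k+sW_k$, with associated operators $\Curl$ and $\Div$. The field equations, the Bianchi identity and $[\bD_\mu,\bD_\nu]\Phi=F_{\mu\nu}\Phi$ read
\begin{gather*}
\cD_\tau E+2E=-\Curl B-sJ(\Phi,\Pi)+(\kappa-\tr\kappa)E,\qquad
\cD_\tau B+2B=\Curl E+(\kappa-\tr\kappa)B,\\
\cD_\tau\Pi+\Pi=\cD\Pi_0+sE\Phi-\kappa\Pi,\qquad
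\cD_\tau\Pi_0+3\Pi_0=\Div\Pi-sU'(\Phi)-(\tr\kappa)\Pi_0,\\
\cD_\tau\Phi=s\Pi_0,\qquad \cD\Phi=s\Pi,\qquad \Curl\Pi=sB\Phi,\qquad \Div E=-sJ(\Phi,\Pi_0),\qquad \Div B=0.
\end{gather*}
Project onto $\fm$, $V_\parallel$ and $V_\perp$, and multiply by $s^{3/2}$. The linear terms give \eqref{eq:v} and \eqref{eq:z}. By \eqref{W}, the nonlinear terms are $s^{-1/2}q(v,v)$, $s^{-1}q(v,\cF)$ and $s^{-1/2}\theta*v$.

Next project onto $\fh$ and multiply by $s^2$. Since $[\fm,\fh]\subset\fm$ and $\fh V_\perp\subset V_\perp$, the massive fields contribute only terms $q(v,v)$. In the evolution equation for $s^2E^\fh$, their contribution is
\[
-s^3\big([W_0,E^\fm]+[W\times B^\fm]+J(\varphi,\Pi^\perp)\big)^\fh .
\]
The three terms contain $z_2$, $z_1$ and $z_3$ respectively, which proves \eqref{eq:F}. Finally, \eqref{eq:psi} follows from $F^\fh_{\mu\nu}=f_{\mu\nu}+[W_\mu,W_\nu]^\fh$, since the electric components of the last term contain $W_0$.
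\end{proof}

\begin{lemma}\label{lem:grav}
We have $\cT=q(v,v)+s^{-1}\cF*\cF$, and
\begin{align}
D_\tau\cC&=i\curl\cC+L(\cT,D\cT)+s^{-1/2}\theta*(\cC,\cT),\label{eq:C}\\
D_\tau\theta+\tfrac12\theta&=s^{-1/2}\big(L(\cC,\cT)-\theta^2\big),\qquad
\p_\tau\tr\theta+\tfrac12\tr\theta=s^{-1/2}\big(L(\cT)-|\theta|^2\big),\label{eq:th}\\
D_k\theta_{lm}-D_l\theta_{km}&=s^{-1/2}L(\cC,\cT),\qquad
\widehat\Rm=s^{-1/2}L(\theta)+s^{-1}\big(\theta*\theta+L(\cC,\cT)\big).\label{eq:GC}
\end{align}
In \eqref{eq:C}, $\curl$ is the symmetrized curl, which is formally self-adjoint on symmetric trace-free tensors.
\end{lemma}

\begin{proof}
The form of $\cT$ follows from \eqref{vac} and $\fh\perp\fm$. By the Einstein equations, $s^3\mathrm{Riem}(g)=L(\cC,\cT)$. Now \eqref{eq:th} is the Riccati equation $\p_sK+K^2=-\mathrm{Riem}(\cdot,e_0)e_0$ and its trace, in which the Weyl tensor does not occur. The identities \eqref{eq:GC} are the Codazzi and Gauss equations.

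For a geodesic, irrotational congruence, the evolution part of the Bianchi identities is (see \cite[Section 2]{EvE})
\begin{align*}
(\p_s+\tr K)(\mathbb E+\tfrac12\pi)-s^{-1}\curl\mathbb H&=\mathring K*\mathbb E+K*T+s^{-1}L(DT),\\
(\p_s+\tr K)\mathbb H+s^{-1}\curl(\mathbb E+\tfrac12\pi)&=\mathring K*\mathbb H+K*T+s^{-1}L(DT),
\end{align*}
where $\mathring K$ is the trace-free part of $K$. Multiplying by $s^4$ gives \eqref{eq:C}.
\end{proof}

\subsection{Some basic lemmas}

\begin{lemma}\label{lem:basic}
Assume $\frac14h\le\gamma\le4h$. For sections with finite Sobolev norms, and with constants independent of the connection,
\begin{gather}
\|\phi\|_{L^6}\ls\|\phi\|_1,\qquad \|\phi\|_{L^\infty}\ls\|\phi\|_2,\qquad
\|\phi\|_l\ls\|\phi\|^{1-l/k}\|\phi\|_k^{l/k}\quad(0<l\le k\le N),\label{sob}\\
\Big\|\prod_{b=1}^n|D^{l_b}\phi_b|\Big\|\ls\sum_{b=1}^n\|D^k\phi_b\|\prod_{c\ne b}\|\phi_c\|_{L^\infty},
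\qquad k=\sum_bl_b\le N.\label{prod}
\end{gather}
If $\mathcal A=\mathcal A^jD_j$ has parallel coefficients, then
\begin{equation}\label{comm}
\big|[D^k,D_\tau-\mathcal A]\phi\big|\ls\sum_{l+l'=k}|D^l\kappa||D^{l'}\phi|
+\sum_{l+l'=k-1}\big(|D^l\Rm|+|D^l\psi|\big)|D^{l'}\phi|.
\end{equation}
The terms with $\psi$ are absent when $\phi$ is gauge invariant.
\end{lemma}

\begin{proof}
The first two bounds follow from Kato's inequality and the scalar embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ on $(\Sigma,h)$. The third, and the inequality
\[
\|D^l\phi\|_{L^{2k/l}}\ls\|\phi\|_{L^\infty}^{1-l/k}\|D^k\phi\|^{l/k},
\]
are proved in \cite[Section 12]{Ha}. That proof uses only integration by parts and H\"older's inequality, so it applies to any metric connection over a complete manifold. H\"older's and Young's inequalities then give \eqref{prod}. Estimate \eqref{comm} follows by induction from
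\[
[D_\tau,D_k]\phi=\kappa*D\phi+D\kappa*\phi+\sE_k\phi,\qquad [D_k,D_l]\phi=\Rm*\phi+\epsilon_{klm}\sB_m\phi.\qedhere
\]
\end{proof}

Call data at time $\tau_1$ \emph{regular} if they are smooth, $\gamma$ is uniformly equivalent to $h$ and has positive injectivity radius, $\sup|\varphi|$ is small enough for Section 2.1 to apply, and all Sobolev norms of $u$ and $\cC$ are finite. Note that $\cC$ is determined by the data through the Gauss and Codazzi equations.

\begin{lemma}\label{lem:loc}
Regular data at time $\tau_1$ have a development of the form $g=-ds^2+s^2\gamma$ on an interval $[\tau_1,\tau_1+T]$. It is regular at each time, and its norms are continuous in $\tau$. The number $T>0$ depends only on bounds for $\tau_1$, $\sup|\varphi|$, $\|(u,\cC)\|_{N-1}$, $\gamma$ and its injectivity radius.
\end{lemma}

\begin{proof}
On balls of a fixed radius, in normal coordinates and radial gauge, the data are bounded in each $C^k$, uniformly in the centre. In wave coordinates and Lorenz gauge, \eqref{EYMH} is a quasi-diagonal system of wave equations which propagates the gauge conditions. The classical local existence and geometric uniqueness theorems \cite{CB} therefore give a development in which the normal exponential map is a diffeomorphism for a uniform time, with all fields bounded in each $C^k$.

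We may now view \eqref{eq:v} and the evolution equation in \eqref{eq:F} as a linear homogeneous symmetric hyperbolic system for $(v,\cF)$, whose coefficients are bounded with all their derivatives. Hence $(v,\cF)$ is continuous in every Sobolev space. Then \eqref{eq:C} and \eqref{eq:th} form such a system for $(\cC,\theta)$, with a source in every Sobolev space.
\end{proof}

\subsection{Bootstrap assumptions}

Define $\cE_{-1}=0$, $\cE_0=\|(v,\cF)\|$, and
\[
\cE_k^2=\|(v,\cF,\tr\theta)\|_k^2+\|(\theta,\cC)\|_{k-1}^2,\qquad k\ge1.
\]
The gauge transformation used in Section 2.1 is a smooth function of $\Phi$ near $\Phi_0$. So \eqref{eps2} and the Gauss and Codazzi equations give $\cE_N(\tau_0)\ls\ve$. We consider a regular solution on $[\tau_0,\tau^*)$ and assume
\begin{gather}
\tfrac14h\le\gamma\le4h,\qquad \cE_N\le\ve_1s^2,\label{BA1}\\
\|u\|+\|v\|_{L^\infty}\le\ve_2,\qquad \|\cC\|+\|\cF\|_{L^\infty}\le\ve_2s^\delta.\label{BA2}
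\end{gather}
The small numbers $\ve\le\ve_1\le\ve_2$ are chosen in Section 5. Put
\[
\ve_*=\ve_1^{1/25}\ve_2^{24/25}\in[\ve_1,\ve_2].
\]

\begin{corollary}\label{cor}
Under \eqref{BA1}--\eqref{BA2},
\begin{equation}\label{mid}
\|(u,\cC,\cT,\psi)\|_{10}+\|(u,\cC,\cT,\psi)\|_{C^8}\ls\ve_*s^{0.1},\qquad
\|(\kappa,\widehat\Rm)\|_{C^8}\ls\ve_*s^{-0.4}.
\end{equation}
Moreover $\frac12h\le\gamma\le2h$, and the injectivity radius of $\gamma$ exceeds $2T_0$, where $T_0\in(0,1]$ depends only on $h$.
\end{corollary}

\begin{proof}
For $u$ and $\cC$, interpolate between $L^2$ and $H^{249}$, using $\frac{10}{249}\ge\frac1{25}$ and $\frac{20}{249}+\delta<0.1$. The rest of \eqref{mid} follows from \eqref{eq:psi} and Lemmas \ref{lem:grav} and \ref{lem:basic}. The bound on $\gamma$ follows by integrating $\p_\tau\gamma=2\kappa$.

The curvature of $\gamma$ is negative. Hence there are no conjugate points and no contractible geodesic loops, and the length of a noncontractible loop is bounded below by comparison with $h$.
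\end{proof}

\section{Pointwise estimates}

In this section we improve \eqref{BA2}, assuming \eqref{BA1}--\eqref{BA2}. We write
\[
\phi\simeq\phi'\qquad\text{if}\qquad\|\phi-\phi'\|_3\ls\ve_*s^{-1/4}.
\]
Such errors are integrable in $\tau$, both in $H^3$ and in $C^1$. By \eqref{mid}, any bilinear expression in $u,\cC,\cT,\psi$ and their first derivatives is $\simeq0$ once multiplied by $s^{-1/2}$. Since $\|\tr\kappa\|_{L^\infty}$ is integrable in $\tau$, the variation of the volume form changes the $L^2$ estimates below only by a bounded factor.

\subsection{Pointwise estimates of the massive modes}

Define
\[
Mw=(-\Theta^*w_2,\ \Theta w_1,\ \Xi w_4,\ -\Xi w_3),\qquad Pw=(-\tfrac12w_1,\ \tfrac12w_2,\ \tfrac32w_3,\ -\tfrac32w_4).
\]
The map $M$ is skew-symmetric and invertible, and $PM=-MP$.

\begin{lemma}\label{lem:v}
Let $\tilde w=w+\frac1{2s}M^{-1}Pw$. Then
\begin{equation}\label{v}
\|z\|_9\ls\ve_*s^{-0.9},\qquad \tilde w\simeq w,\qquad D_\tau\tilde w\simeq sM\tilde w,\qquad \|v\|+\|v\|_{L^\infty}\ls\ve_*.
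\end{equation}
\end{lemma}

\begin{proof}
The first two statements follow from \eqref{eq:z} and \eqref{mid}. Hence \eqref{eq:v} gives $D_\tau w\simeq sMw+Pw$, and
\[
D_\tau\tilde w\simeq sMw+Pw+\tfrac12M^{-1}PMw=sMw+\tfrac12Pw=sM\tilde w.
\]
As $M$ is skew-symmetric, $\p_\tau|\tilde w|\le|D_\tau\tilde w-sM\tilde w|$. Integrating along the $s$-lines gives the last bound.
\end{proof}

\subsection{Lower order estimates of the massless modes}

\begin{lemma}\label{lem:low}
We have
\begin{gather}
D_\tau\psi\simeq i\curl\psi,\qquad \|\dv\psi\|_{L^\infty}\ls\ve_*,\qquad \|D\dv\psi\|\ls\ve_*\tau,\label{psi}\\
\|(\psi,\cF,\theta)\|\ls\ve_*,\qquad \|\cC\|\ls\ve_*\tau^2.\label{low}
\end{gather}
\end{lemma}

\begin{proof}
The Bianchi identity for $a$ gives $D_\tau\sB=\curl\sE+\kappa*\sB\simeq\curl\sE$. By \eqref{eq:v} and \eqref{mid}, we have $\|D_\tau z\|_9\ls\ve_*s^{0.1}$ and $\|D_\tau v\|_9\ls\ve_*s^{1.1}$. Together with the bound on $z$ in \eqref{v}, this shows that
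\[
q(z,v)\simeq0,\qquad D_\tau\big(s^{-1}q(z,v)\big)\simeq0,\qquad D\big(s^{-1}q(v,v)\big)\simeq0.
\]
So the real parts of \eqref{eq:F} and \eqref{eq:psi} give $D_\tau\sE\simeq-\curl\sB$. This proves the first relation in \eqref{psi}. Since $i\curl$ is skew-adjoint, $\|\psi\|\ls\ve_*$, and the same bound holds for $\cF\simeq\psi$.

Next we differentiate the equation for $\tilde w$. Up to an error of size $\ve_*s^{-1/4}$ in $L^2$,
\[
D_\tau D_k\tilde w=sMD_k\tilde w+\sE_k\tilde w .
\]
Here $\|\sE_k\tilde w\|\ls\|\psi\|\|\tilde w\|_{L^\infty}\ls\ve_*^2$. Hence $\|v\|_1\ls\ve_*\tau$, and $\|q(v,v)\|_1\ls\ve_*^2\tau$. Since $\dv\psi\simeq q(v,v)$, the rest of \eqref{psi} follows.

In the same way $\|\cT\|_1\ls\ve_*\tau$, so \eqref{eq:C} gives $\|\cC\|\ls\ve_*\tau^2$. Finally, \eqref{eq:th} gives $D_\tau\theta+\frac12\theta\simeq0$, whence $\|\theta\|\ls\ve_*$.
\end{proof}

\subsection{A null form estimate for the massless gauge field}

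In this subsection $\gamma$ is a \emph{time-independent} metric, with $\frac12h\le\gamma\le2h$, $|\Rm|+|D\Rm|\ls1$, and injectivity radius larger than $2T_0$. Time is denoted by $t$. Let $a$ be a smooth $G_0$-connection on $[0,T]\times\Sigma$, where $T\le T_0$, and define $\psi=\sE+i\sB$ from its curvature as before. We assume that all Sobolev norms of $\psi$ and $D_t\psi$ are bounded. Put
\[
p=i\curl\psi,\qquad j=D_t\psi-p,\qquad \rho=\dv\psi,\qquad |\p\psi|^2=|p|^2+|D\psi|^2.
\]

\begin{lemma}\label{lem:null}
Suppose that, on $[0,T]$,
\[
\|\psi(0)\|+\|j(t)\|_3+\|\rho(t)\|_{L^\infty}\le\sigma,\qquad \|D\rho(t)\|\le\beta.
\]
If $\sigma>0$ is sufficiently small, then
\begin{equation}\label{step}
\|\p\psi(T)\|\le(1+C\sigma)\|\p\psi(0)\|+C(\sigma+\beta).
\end{equation}
No smallness of $\|\p\psi(0)\|$ or $\beta$ is required.
\end{lemma}

\begin{proof}
\emph{Step 1. The equations and their null structure.} We use the identities
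\[
[D_t,D_k]\psi=[\sE_k,\psi],\qquad \dv\curl\psi=[\sB_k,\psi_k],\qquad
\curl\curl\psi=D\rho-\Delta\psi+\Ric\,\psi+[\sB\times\psi].
\]
Since $\psi=\sE+i\sB$ and $[\psi_k,\psi_k]=0$, they give
\begin{equation}\label{wave}
D_tp=\Delta\psi+\mathcal G,\qquad \mathcal G=i[\psi\times\psi]-D\rho-\Ric\,\psi+i\curl j,\qquad D_t\rho=\dv j.
\end{equation}

For a unit vector $n$, the map $\Lambda_n=-i\,n\times$ on complex vectors is Hermitian, with simple eigenvalues $1,0,-1$. Write $\psi=\psi_++\psi_0+\psi_-$ accordingly. The good components for the null direction $\p_t+n$ are measured by
\[
|\psi|_n^2=|\psi|^2-\la\psi,\Lambda_n\psi\ra=|\psi_0|^2+2|\psi_-|^2,\qquad
|\p\psi|_n^2=|p+D_n\psi|^2+|D_\perp\psi|^2,
\]
where $D_\perp$ denotes the derivatives orthogonal to $n$.

The field $\psi_+$ is the tensor product of one vector with one element of $\fh\otimes\mathbb C$, so $[\psi_+\times\psi_+]=0$. Also, for a spatial vector $X$,
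\[
f(\p_t+n,X)=X\cdot(\sE-n\times\sB)=X\cdot\operatorname{Re}(1-\Lambda_n)\psi.
\]
Thus, for every $n$,
\begin{equation}\label{good}
|[\psi\times\psi]|\ls|\psi||\psi|_n,\qquad |\sE\cdot n|\le|\psi|_n,\qquad |f(\p_t+n,X)|\ls|\psi|_n|X|.
\end{equation}

\emph{Step 2. Energies and fluxes.} Since $i\curl=-\Lambda_{X_k}D_k$, we have
\begin{align*}
\p_t|\psi|^2+D_k\la\psi,\Lambda_{X_k}\psi\ra&=2\la\psi,j\ra,\\
\p_t|\p\psi|^2-2D_k\la p,D_k\psi\ra&=\mathcal S:=2\la p,\mathcal G\ra+2\la D_k\psi,[\sE_k,\psi]+D_kj\ra.
\end{align*}
Split the sum over $k$ in $\mathcal S$ into the direction $n$ and its orthogonal complement. As $n$ is arbitrary, \eqref{good} gives
\begin{equation}\label{S}
|\mathcal S|\ls|\psi|\,\mathcal N+|\p\psi|\big(|D\rho|+|\psi|+|Dj|\big),\qquad
\mathcal N:=\min_{|n|=1}\big(|\psi|_n|\p\psi|+|\psi||\p\psi|_n\big).
\end{equation}
Define the finite number $Y>0$ by
\[
Y^2=\|\p\psi(0)\|^2+\sigma^2+\int_0^T\!\!\int_\Sigma|\mathcal S|.
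\]
Integrate the two identities over a time slab, over the interior of a backward light cone, and over the exterior of a forward light cone. This gives
\begin{equation}\label{flux}
\|\psi(t)\|\ls\sigma,\qquad\|\p\psi(t)\|\le Y,\qquad \int_\Gamma|\psi|_n^2\ls\sigma^2,\qquad\int_\Gamma|\p\psi|_n^2\le Y^2.
\end{equation}
Here $\Gamma$ is any forward or backward cone with vertex in $[0,T]\times\Sigma$, cut off to this slab. Its generators are $\p_t+n$, and its measure is $dt$ times the area of the spheres.

\emph{Step 3. A pointwise bound.} We claim that, for $0<t\le T$,
\begin{equation}\label{Kir}
|\psi(t,x)|\ls t\int_{\mathbb S^2}|\p\psi|(0,\exp_xt\omega)\,d\omega+t^{-1/2}Y.
\end{equation}
Parametrize the backward cone of $(t,x)$ by $(t-r,\exp_xr\omega)$, so that $n=-\p_r$. Write $\iint$ for $\int_0^t\int_{\mathbb S^2}d\omega\,dr$ on this cone. Let $\lambda^2d\omega$ be the area element of the geodesic spheres about $x$. The Jacobi equation gives $\lambda\approx r$, $\lambda'|_{r=0}=1$, and $|\lambda'|+|\lambda''|+|D_\perp\log\lambda|\ls1$, where a prime denotes $\p_r$.

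At time $0$, multiply $|\psi|$ by a cutoff equal to $1$ for $r\le T_0$, and integrate its radial derivative from $r=t$ to $r=2T_0$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{trace}
t\int_{\mathbb S^2}|\psi|^2(0,\exp_xt\omega)\,d\omega\ls\|\psi(0)\|_1^2\ls Y^2.
\end{equation}
Along a generator, $(D_r-D_t)\psi=-(p+D_n\psi)-j$. Hardy's inequality, \eqref{flux} and \eqref{trace} now yield
\begin{equation}\label{Hardy}
\iint|\psi|^2\le2t\int_{\mathbb S^2}|\psi|^2\big|_{r=t}\,d\omega+4\iint r^2|(D_r-D_t)\psi|^2\ls Y^2.
\end{equation}

Choose a unit vector $\xi$ in the fibre at $(t,x)$ with $\la\xi,\psi\ra=|\psi|$, and extend it by parallel transport along the generators. An angular coordinate field $X$ has $|X|\approx r$. The derivative $D_X\xi$ vanishes at $r=0$, and $(D_r-D_t)D_X\xi$ is the curvature of the bundle, evaluated on $(\p_r-\p_t,X)$ and applied to $\xi$. By \eqref{good},
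\[
|D_\perp\xi|\ls\frac1r\int_0^rr'\big(1+|\psi|_n\big)\,dr'.
\]
Hardy's inequality for averages and \eqref{flux} therefore give
\begin{equation}\label{xi}
\iint|D_\perp\xi|^2\ls\iint r^2\big(1+|\psi|_n^2\big)\ls1.
\end{equation}

Let $\Delta_\perp$ be the connection Laplacian of the spheres, so that $\lambda\Delta\psi=D_r^2(\lambda\psi)-\lambda''\psi+\lambda\Delta_\perp\psi$. By \eqref{wave}, the quantity $Z=\lambda p+D_r(\lambda\psi)$ satisfies
\[
(D_t-D_r)Z=\lambda\Delta_\perp\psi+\lambda\mathcal G+\lambda[\sE_r,\psi]+D_r(\lambda j)-\lambda''\psi.
\]
At $r=0$ it equals $\psi(t,x)$. Hence
\begin{equation}\label{rep}
4\pi|\psi(t,x)|=\int_{\mathbb S^2}\la\xi,Z\ra\big|_{r=t}\,d\omega
+\iint\big\la\xi,\ \lambda\Delta_\perp\psi+\lambda\mathcal G+\lambda[\sE_r,\psi]+D_r(\lambda j)-\lambda''\psi\big\ra.
\end{equation}
By \eqref{trace}, the first integral is bounded by the right side of \eqref{Kir}. We show that every other term is $O(Y)$.

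Integration by parts on each sphere, followed by \eqref{flux} and \eqref{xi}, gives
\[
\Big|\iint\la\xi,\lambda\Delta_\perp\psi\ra\Big|=\Big|\iint\lambda^2\la D_\perp(\lambda^{-1}\xi),D_\perp\psi\ra\Big|
\ls\iint\big(1+|D_\perp\xi|\big)\,r|\p\psi|_n\ls Y.
\]
By \eqref{good}, \eqref{flux} and \eqref{Hardy}, the two bracket terms contribute at most a constant times $\iint r|\psi|_n|\psi|\ls\sigma Y$. The terms $\lambda\Ric\,\psi$ and $\lambda''\psi$ contribute $O(Y)$ by \eqref{Hardy}. The terms with $j$ contribute $O(\sigma)$, since $\|j\|_{C^1}\ls\sigma$.

There remains the term with $D\rho$. Identify the cone with the ball $B(x,t)$, on which the induced connection is $\tilde D=D-dr\otimes D_t$. By \eqref{wave}, $D\rho=\tilde D\rho+dr\otimes\dv j$. The volume element is $\lambda^2d\omega\,dr$, and $|\tilde D(\lambda^{-1}\xi)|\ls r^{-2}+r^{-1}|D_\perp\xi|$. Integrating $\tilde D$ by parts on the ball, we obtain
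\[
\Big|\iint\la\xi,\lambda D\rho\ra\Big|\ls\sup|\rho|\Big(1+\iint r|D_\perp\xi|\Big)+\sup|Dj|\ls\sigma.
\]
Since $\sigma\le Y$, this proves \eqref{Kir}.

\emph{Step 4. The cubic term.} Insert \eqref{Kir} for the factor $|\psi|$ in $\int_0^T\!\int_\Sigma|\psi|\mathcal N$. Since $\int_\Sigma\mathcal N\ls\sigma Y$, the term $t^{-1/2}Y$ contributes $O(\sigma Y^2)$.

In the other term, put $y=\exp_xt\omega$ and $b(y)=|\p\psi|(0,y)$, and bound the minimum in \eqref{S} by its value at $n=-\omega$. By the Cauchy--Schwarz inequality in $(t,x,\omega)$ and \eqref{flux}, this term is at most a constant times
\[
Y\Big(\int b(y)^2\,t^2|\psi(t,x)|_{-\omega}^2\,d\omega\,dx\,dt\Big)^{1/2}
+\sigma\Big(\int b(y)^2\,t^2|\p\psi(t,x)|_{-\omega}^2\,d\omega\,dx\,dt\Big)^{1/2}.
\]
Write $x=\exp_yt\omega'$. By Liouville's theorem for the geodesic flow, $d\omega\,dx=d\omega'\,dy$. For fixed $y$, the points $(t,x)$ fill the forward cone of $(0,y)$, and its generator at $(t,x)$ is $\p_t-\omega$. So the integrals in $(t,\omega')$ are comparable to the fluxes in \eqref{flux}. As $\|b\|\le Y$, both terms are $O(\sigma Y^2)$.

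Returning to \eqref{S}, we have shown that
\[
Y^2\le\|\p\psi(0)\|^2+\sigma^2+C\sigma Y^2+C(\sigma+\beta)Y.
\]
Divide by $Y\ge\max\{\|\p\psi(0)\|,\sigma\}$ and absorb the term $C\sigma Y$. This proves \eqref{step}.
\end{proof}

\subsection{Pointwise estimates of the massless gauge field}

We return to the solution satisfying \eqref{BA1}--\eqref{BA2}.

\begin{lemma}\label{lem:F}
We have $\|\cF\|_{L^\infty}\ls\ve_*s^\delta$.
\end{lemma}

\begin{proof}
Let $[\tau_1,\tau_1+T]\subset[\tau_0,\tau^*)$ with $T\le T_0$. On this interval, $\p_\tau\gamma=2\kappa$ and \eqref{mid} give $\|\gamma(\tau)-\gamma(\tau_1)\|_{C^5}\ls\ve_*s^{-0.4}$.

Keep the connection $a$, but define $\psi$, $D$ and $D_\tau$ with the frozen metric $\gamma(\tau_1)$. This changes $\psi$ and each term of \eqref{psi} by $O(\ve_*s^{-0.3})$ in the relevant norm. Thus Lemma \ref{lem:low} allows us to apply Lemma \ref{lem:null}, with $\sigma=C\ve_*$ and $\beta=C\ve_*\tau_1$. Returning to the true metric, we find
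\[
\|\p\psi(\tau_1+T)\|\le(1+C\ve_*)\|\p\psi(\tau_1)\|+C\ve_*\tau_1.
\]
Iteration and \eqref{low} give
\[
\|\psi\|_1\ls\omega_1(\tau):=\ve_*\tau^2s^{C\ve_*}.
\]

Now commute the first relation in \eqref{psi} with up to two derivatives. By \eqref{comm}, the only terms quadratic in $\psi$ are bounded by $|\psi|(|\psi|+|D\psi|)$. Their $L^2$ norm is at most
\[
\|\psi\|_{L^6}\big(\|\psi\|_{L^3}+\|D\psi\|_{L^3}\big)\ls\|\psi\|_1^{3/2}\|\psi\|_2^{1/2}.
\]
The curvature terms are $O(\|\psi\|_1)$, and all the others are $O(\ve_*s^{-1/4})$. Therefore $\omega_2(\tau)=\sup_{[\tau_0,\tau]}\|\psi\|_2$ satisfies $\omega_2\ls\tau\big(\omega_1+\omega_1^{3/2}\omega_2^{1/2}\big)$. Hence
\[
\omega_2\ls\tau\omega_1+\tau^2\omega_1^3\ls\ve_*\tau^8s^{3C\ve_*}\ls\ve_*s^\delta,
\]
provided $3C\ve_*\le\delta/2$. The lemma follows from \eqref{sob} and $\cF\simeq\psi$.
\end{proof}

\section{Energy estimates}

The top-order energy may grow like a fixed power of $s$. What matters is that this power is small compared with $N$.

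\begin{lemma}\label{lem:energy}
Under \eqref{BA1}--\eqref{BA2}, we have $\cE_N\ls\ve s^2$.
\end{lemma}

\begin{proof}
Let $1\le k\le N$. By \eqref{prod}, \eqref{BA2}, \eqref{mid}, \eqref{eq:psi} and Lemma \ref{lem:grav},
\begin{equation}\label{tame}
\|q(v,v)\|_k+\|\cT\|_k\ls\ve_2\cE_k,\qquad \|\widehat\Rm\|_{k-1}\ls s^{-1/2}\cE_k,\qquad
\|\psi\|_{k-1}\ls\cE_{k-1},\qquad \|\psi\|_{L^\infty}\ls s^\delta.
\end{equation}

We first recover the highest derivative of $\theta$. For a tensor-valued one-form $\phi$, the Bochner formula gives
\[
\|D\phi\|^2\le\|\curl\phi\|^2+\|\dv\phi\|^2+C\|\Rm\|_{L^\infty}\|\phi\|^2.
\]
Apply this to $\phi=D^{k-1}\theta$, viewed as a one-form in the first index of $\theta$. The Codazzi equation in \eqref{eq:GC} and its trace express $\curl\theta$ and $\dv\theta-D\tr\theta$ as $s^{-1/2}L(\cC,\cT)$. Commuting with $D^{k-1}$ produces terms $D^l\Rm*D^{l'}\theta$ with $l+l'=k-2$. These are $O(\cE_k)$ in $L^2$, by \eqref{prod}, \eqref{mid} and \eqref{tame}. Thus
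\begin{equation}\label{thtop}
\|\theta\|_k\ls\cE_k,\qquad\|\kappa\|_k\ls s^{-1/2}\cE_k.
\end{equation}

Now differentiate the equations for $v$, $\cF$ and $\tr\theta$ up to $k$ times, and those for $\theta$ and $\cC$ up to $k-1$ times. Pair each with the corresponding derivative of the unknown, and integrate over $\Sigma$. The principal spatial operators in \eqref{eq:v}, \eqref{eq:F} and \eqref{eq:C} are skew-adjoint, and so is $sM$. They contribute nothing. The other terms contribute to $\frac d{d\tau}\cE_k$ as follows.
\begin{enumerate}
\item The diagonal linear terms in \eqref{eq:v} and \eqref{eq:th} give at most $\frac32\cE_k$. The term $s^{-1/2}L(\cC)$ in \eqref{eq:th} gives $O(s^{-1/2}\cE_k)$. It is absent from the equation for $\tr\theta$, so no derivative is lost.
\item The terms $q(v,v)$ and $q(z,v)$ in \eqref{eq:F}, and the terms linear in $\cT$ and $D\cT$, give $O(\ve_2\cE_k)$ by \eqref{tame}.
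\item Every other nonlinear term carries a factor $s^{-1/2}$. By \eqref{prod}, \eqref{mid}, \eqref{tame} and \eqref{thtop}, it gives $O(\ve_2s^{-0.4}\cE_k)$. The same bound holds for the terms of \eqref{comm} containing $\kappa$ or $\widehat\Rm$, and for the variation of the volume form.
\item The constant part of $\Rm$ in \eqref{comm} gives $O(\cE_{k-1})$.
\item The terms of \eqref{comm} containing $\psi$ occur only for $v$ and $\cF$. They involve at most $k-1$ derivatives in total, so they give $O(s^\delta\cE_{k-1})$ by \eqref{prod}, \eqref{BA2} and \eqref{tame}.
\end{enumerate}
For $k=0$ there are no commutators, and each nonlinear term in the equations for $v$ and $\cF$ contains one of these two fields. Hence, if $\ve_2$ is small,
\[
\frac d{d\tau}\cE_k\le\Big(\frac74+Cs^{-1/2}\Big)\cE_k+Cs^\delta\cE_{k-1},\qquad0\le k\le N.
\]
Since $s^{-1/2}$ is integrable in $\tau$, Gronwall's inequality and induction on $k$ give $\cE_k\ls\ve s^{7/4+k\delta}$. As $N\delta=\frac14$, the lemma follows.
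\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemmas \ref{lem:v}, \ref{lem:low}, \ref{lem:F} and \ref{lem:energy}, there are constants $C_1,C_2\ge1$, independent of $\ve,\ve_1,\ve_2$ and $\tau^*$, such that
\[
\cE_N\le C_1\ve s^2,\qquad \|u\|+\|v\|_{L^\infty}\le C_2\ve_*,\qquad \|\cC\|+\|\cF\|_{L^\infty}\le C_2\ve_*s^\delta.
\]
We enlarge them so that these bounds hold for the data. Choose
\[
\ve_1=2C_1\ve,\qquad\ve_2=(2C_2)^{25}\ve_1.
\]
Then $C_2\ve_*=\frac12\ve_2$, and $\ve_2$ is as small as required once $\ve$ is small. Together with Corollary \ref{cor}, this strictly improves \eqref{BA1}--\eqref{BA2}. By Lemma \ref{lem:loc} and continuity, the solution exists and obeys these bounds for all $\tau\ge\tau_0$.

The first line of \eqref{decay} follows from \eqref{BA2}, and the curvature bound follows from \eqref{mid}. By \eqref{eq:th} and \eqref{mid},
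\[
\p_\tau|\kappa|+(1-C\ve s^{-0.4})|\kappa|\le C\ve s^{-0.9},
\]
so $|\kappa|\ls\ve s^{-0.9}$. Hence $\gamma$ converges at the stated rate to a complete metric $\gamma_\infty$. By \eqref{mid}, the convergence holds in $C^5$ and $\gamma_\infty$ is hyperbolic.

In a gauge with $a(\p_s)=0$ and in the parallel frame, \eqref{v} shows that $\p_\tau(e^{-sM}\tilde w)$ is $O(\ve s^{-1/4})$ in $L^2\cap L^\infty$. So there is $w_\infty\in L^2\cap L^\infty(\Sigma)$ such that
\begin{equation}\label{scat}
\|w-e^{sM}w_\infty\|_{L^2\cap L^\infty}+\|z\|_{L^2\cap L^\infty}\le C\ve s^{-1/4}.
\end{equation}

Since $\gamma$ is uniformly equivalent to the complete metric $h$, the slices are Cauchy surfaces. Along an affinely parametrized future-directed causal geodesic with spatial velocity $X$, we have $\ddot s=-g(KX,X)\le0$, because $|\kappa|<1$. Thus $\dot s$ is bounded, and so is $|X|_g\le\dot s$. On a bounded parameter interval the geodesic therefore stays in a compact subset of the tangent bundle. This proves future completeness.
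\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first solve the equations on $\Omega$. Let $(\hat g,\hat A)$ be obtained from \eqref{KN} by multiplying $g-\eta$ and $A$ by a cutoff that vanishes for $|x|\le0.75$ and equals $1$ for $|x|\ge0.9$. Impose the wave map gauge with target $\hat g$ and the condition $\nabla^\mu(A-\hat A)_\mu=0$. On the initial graph, take the lapse, the shift and the normal component of $A$ from $(\hat g,\hat A)$.

The reduced equations are quasi-diagonal wave equations. On bounded sets, their data and coefficients are $O(\ve)$-close to those of the vacuum. By the local theory \cite{CB}, for small $\ve$ they have a smooth solution on $\{2+\chi\le t\le8,\ |x|\le7\}$. It solves \eqref{EYMH} and is $O(\ve)$-close to $(\eta,0,\Phi_0)$ in $C^{N+3}$.

For $|x|\ge1$, \eqref{KN} solves the same reduced equations with the same data. The speed of propagation is $1+O(\ve)$, so the two solutions agree where $|x|\ge t-0.9$. On $\Omega\cap\{|x|\ge5\}$ we have $t-|x|\le\sqrt{34}-5<0.9$. We can therefore extend the solution by \eqref{KN} to all of $\Omega$, and slightly beyond its future boundary $\Sigma=\{t=\sqrt{9+|x|^2}\}$.

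Next we verify \eqref{eps2} on $\Sigma$. Near $\Sigma$, write $\eta=-d\bar s^2+\bar s^2h$, where $\bar s=\sqrt{t^2-|x|^2}$, $h$ is the metric of hyperbolic space, and $x=\bar s\,\omega\sinh\varrho$. On $\{|x|\le5\}$ the required bounds have just been proved. For $|x|\ge5$, use the functions
\[
t-|x|=\bar se^{-\varrho},\qquad\zeta=|x|^{-1}=(\bar s\sinh\varrho)^{-1},\qquad\omega=x/|x|.
\]
All their derivatives of positive order, measured with $d\bar s^2+h$, are $O(\zeta)$.

Write $\ell=-dt+l\cdot dx$. Then $l\cdot x=r$, so
\[
\ell+d(t-|x|)=\zeta^{-2}\Big(1-\frac r{|x|}\Big)d\zeta+\zeta^{-1}(l-\omega)\cdot d\omega.
\]
The functions $r/|x|=1+O(\zeta^2)$ and $l=\omega+O(\zeta)$ are smooth in $(\zeta,\omega)$ up to $\zeta=0$. Hence the right side is a smooth one-form in $(\zeta,\omega)$. It follows that $\ell$ and all its derivatives are $O(\zeta)$. By \eqref{KN},
\[
g-\eta=O(\ve e^{-3\varrho}),\qquad A=O(\ve e^{-2\varrho}),
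\]
with all derivatives. The volume element of $h$ is $\sinh^2\!\varrho\,d\varrho\,d\omega$, so these quantities lie in every Sobolev space, with norms $O(\ve)$. Thus $\Sigma$ is spacelike, and its data satisfy \eqref{eps2} with $C\ve$ in place of $\ve$.

Theorem \ref{thm2} now gives the solution on $[3,\infty)\times\Sigma$, together with \eqref{decay} and \eqref{scat}. By local geometric uniqueness, it joins smoothly to the solution on $\Omega$. A past-inextendible causal curve starting above $\Sigma$ meets $\Sigma$. It then stays in $\Omega$, where $g$ is uniformly close to $\eta$, and reaches the initial graph. So the union is a globally hyperbolic development of the data.

It remains to consider a future-inextendible causal geodesic $c$ that never meets $\Sigma$. Along it $t\to\infty$, so it eventually lies in $\Omega\cap\{|x|>5\}$, where $\p_t$ is a Killing field. The conserved quantity $-g(\p_t,\dot c)$ is comparable to $\dot t$, because $g$ is close to $\eta$ and $\dot c$ is causal. Hence $\dot t$ is bounded, and the affine parameter tends to infinity. This completes the proof.
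\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).
\bibitem{AM} L. Andersson, V. Moncrief, Einstein spaces as attractors for the Einstein flow, J. Differential Geom. 89 (2011).
\bibitem{BF} H. Barzegar, D. Fajman, Stable cosmologies with collisionless charged matter, J. Hyperbolic Differ. Equ. 19 (2022).
\bibitem{BZ} L. Bieri, N. Zipser, Extensions of the Stability Theorem of the Minkowski Space in General Relativity, AMS/IP, 2009.
\bibitem{BFK} V. Branding, D. Fajman, K. Kr\"oncke, Stable cosmological Kaluza--Klein spacetimes, Comm. Math. Phys. 368 (2019).
\bibitem{CB} Y. Choquet-Bruhat, General Relativity and the Einstein Equations, Oxford Univ. Press, 2009.
\bibitem{CK} D. Christodoulou, S. Klainerman, The Global Nonlinear Stability of the Minkowski Space, Princeton Univ. Press, 1993.
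\bibitem{ChS} P. Chru\'sciel, J. Shatah, Global existence of solutions of the Yang--Mills equations on globally hyperbolic four dimensional Lorentzian manifolds, Asian J. Math. 1 (1997).
\bibitem{CoS} J. Corvino, R. Schoen, On the asymptotics for the vacuum Einstein constraint equations, J. Differential Geom. 73 (2006).
\bibitem{DLW} S. Dong, P. G. LeFloch, Z. Wyatt, Global evolution of the U(1) Higgs boson: nonlinear stability and uniform energy bounds, Ann. Henri Poincar\'e 22 (2021).
\bibitem{EM} D. Eardley, V. Moncrief, The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space I, II, Comm. Math. Phys. 83 (1982).
\bibitem{EvE} G. F. R. Ellis, H. van Elst, Cosmological models (Carg\`ese lectures 1998), in Theoretical and Observational Cosmology, Kluwer, 1999; arXiv:gr-qc/9812046.
\bibitem{FW} D. Fajman, Z. Wyatt, Attractors of the Einstein--Klein--Gordon system, Comm. Partial Differential Equations 46 (2021).
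\bibitem{FWY} A. Fang, Q. Wang, S. Yang, Global solution for massive Maxwell--Klein--Gordon equations with large Maxwell field, Ann. PDE 7 (2021).
\bibitem{Gh} S. Ghanem, Exterior stability of the (1+3)-dimensional Minkowski space-time solution to the Einstein--Yang--Mills equations, arXiv:2310.08196.
\bibitem{GS} R. Glassey, W. Strauss, Singularity formation in a collisionless plasma could occur only at high velocities, Arch. Rational Mech. Anal. 92 (1986).
\bibitem{Ha} R. Hamilton, Three-manifolds with positive Ricci curvature, J. Differential Geom. 17 (1982).
\bibitem{HTY} F. Hou, F. Tao, H. Yin, Global existence and scattering of small data smooth solutions to quasilinear wave systems on $\R^2\times\mathbb T$, II, arXiv preprint (2024).
\bibitem{IP} A. Ionescu, B. Pausader, The Einstein--Klein--Gordon Coupled System: Global Stability of the Minkowski Solution, Princeton Univ. Press, 2022.
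\bibitem{KL} C. Kauffman, H. Lindblad, Global stability of Minkowski space for the Einstein--Maxwell--Klein--Gordon system in generalized wave coordinates, Ann. Henri Poincar\'e 24 (2023).
\bibitem{Kl} S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985).
\bibitem{KM} S. Klainerman, M. Machedon, Space-time estimates for null forms and the local existence theorem, Comm. Pure Appl. Math. 46 (1993); Finite energy solutions of the Yang--Mills equations in $\R^{3+1}$, Ann. of Math. 142 (1995).
\bibitem{KR05} S. Klainerman, I. Rodnianski, Bilinear estimates on curved space-times, J. Hyperbolic Differ. Equ. 2 (2005).
\bibitem{KR07} S. Klainerman, I. Rodnianski, A Kirchoff--Sobolev parametrix for the wave equation and applications, J. Hyperbolic Differ. Equ. 4 (2007).
\bibitem{KWY} S. Klainerman, Q. Wang, S. Yang, Global solution for massive Maxwell--Klein--Gordon equations, Comm. Pure Appl. Math. 73 (2020).
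\bibitem{LM} P. G. LeFloch, Y. Ma, The Global Nonlinear Stability of Minkowski Space for Self-Gravitating Massive Fields, World Scientific, 2017.
\bibitem{LMZ} P. G. LeFloch, Y. Ma, W. Zhang, The global nonlinear stability of Minkowski spacetime with self-gravitating massive Dirac fields, arXiv:2510.20626.
\bibitem{LR05} H. Lindblad, I. Rodnianski, Global existence for the Einstein vacuum equations in wave coordinates, Comm. Math. Phys. 256 (2005).
\bibitem{LR10} H. Lindblad, I. Rodnianski, The global stability of Minkowski space-time in harmonic gauge, Ann. of Math. 171 (2010).
\bibitem{MY} P. Mondal, S.-T. Yau, Global exterior stability of the Minkowski space: coupled Einstein--Yang--Mills perturbations, J. Math. Phys. 65 (2024).
\bibitem{JW} J. Wang, Future stability of the 1+3 Milne model for the Einstein--Klein--Gordon system, Classical Quantum Gravity 36 (2019).
\bibitem{WY} J. Wang, W. Yuan, Global stability of the open Milne spacetime, arXiv preprint.
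\bibitem{QW} Q. Wang, An intrinsic hyperboloid approach for Einstein Klein--Gordon equations, J. Differential Geom. 115 (2020).
\end{thebibliography}
\end{document}
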